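# Simply connected almost complex six-manifolds with $b_2>0$ are complex

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every closed simply connected almost complex $6$-manifold with positive second Betti number admits a complex structure. This settles Yau's problem for these manifolds. The cup product, Pontryagin class, torsion and third Betti number are arbitrary, and no stabilization is needed.

## 1. Introduction

Hashimoto–Sano [HS] and Sano [Sa] constructed non-Kähler Calabi–Yau manifolds with unbounded $b_2$ by smoothing normal crossing unions of blown-up rational varieties. Behind such examples lies the question of how far a complex structure restricts topology. Yau conjectured that every closed almost complex manifold of real dimension at least $6$ is complex [Ya, Problem 52]. Simply connected $6$-manifolds are classified [Wa, Ju, Zh], and Okonek and Van de Ven [OV] studied which of them are complex.

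**Previous results.** To my knowledge, earlier existence theorems concern particular manifolds or families.

- $S^3\times S^3$ is complex [CE], and so is $\#_k(S^3\times S^3)$ for $k\ge2$ [Fr, LT].
- There are non-Kähler families with unbounded Betti numbers [Ka, FP, HS], and with unbounded Chern numbers on a fixed manifold [Le].
- In 2026, Alpöge and Claude [AC] constructed a complex structure on $S^6$; see Engel [En]. This led to complex structures on $S^2\times S^4$ [GFL, LLZ] and on a rational homology sphere with torsion [Wg].

We prove a general existence theorem.

**Theorem A.** *Let $M$ be a closed, oriented, simply connected smooth $6$-manifold. Let $c\in H^2(M;\mathbb Z)$ be a lift of $w_2(M)$ which is primitive or twice a primitive class. Then $M$ has a complex structure, inducing its orientation, with $c_1=c$.*

Almost complex structures on $M$ are classified up to homotopy by $c_1$ [Wa]. So every almost complex structure with such a first Chern class is homotopic to an integrable one.

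**Corollary B.** *Let $M$ be a closed simply connected smooth $6$-manifold.*

1. *If $b_2(M)>0$, then $M$ is complex if and only if it is almost complex.*
2. *If $H_*(M;\mathbb Z)$ is torsion-free, then $M$ is complex.*

*Proof.* (1) If $w_2=0$, take twice a primitive class. Otherwise divide an integral lift of $w_2$ by its divisibility, which is odd.

(2) Here $w_2$ has an integral lift, so the same argument applies if $b_2>0$. If $b_2=0$, then $M=\#_k(S^3\times S^3)$ with $k\geq0$, and we quote [AC, En, CE, LT]. ∎

Among simply connected $6$-manifolds, this leaves only those whose $H_2$ is finite and nonzero. Theorem A does not use the construction on $S^6$. It does not treat $c=0$ or classes of divisibility at least $3$.

**Method.** As in [Sa], we blow up and then smooth a normal crossing space, but we do not require a trivial canonical bundle. We obtain a holomorphic operation that kills a prescribed class in $H_2$ (§§5–6). This lets us add building blocks to a threefold without changing its homology. The blocks of §7 reach every bordism class, and Kreck's classification theorem finishes the proof.

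Gluing along neighbourhoods of lines is due to Kato [Ka], and its normal crossing description to Donaldson–Friedman [DF]. Replacing an elliptic curve by a Hopf surface is due to Kato and Tsuji [Ka, Ts]. Arnold's linearization theorem was used for related surgeries on surfaces in [AD]. Pulled-back K3 twistor spaces appear in [Le].

Throughout, a *threefold* is a compact connected complex threefold, homology is integral, and $e$ is the Euler characteristic.

## 2. Bordism

Let $H$ be a finitely generated abelian group with a homomorphism $c:H\to\mathbb Z$ and an element $\varepsilon$ with $c(\varepsilon)=2$. Let $\mathcal B(H)$ be the homotopy pullback of
$$K(H,2)\xrightarrow{\,c\bmod 2\,}K(\mathbb Z/2,2)\xleftarrow{\,w_2\,}BSO,$$
and let $\Omega(H)$ be the bordism group of closed $6$-manifolds with normal $\mathcal B(H)$-structure.

On a simply connected oriented manifold, such a structure amounts to a homomorphism $H_2\to H$ whose composite with $c$ reduces to $w_2$. A *labelling* of a simply connected threefold $X$ is a homomorphism $H_2(X)\to H$ whose composite with $c$ is $c_1(X)$. It defines a class $[X]\in\Omega(H)$. We use three facts.

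**(T1)** Suppose two closed simply connected $\mathcal B(H)$-manifolds have the same class and the same Euler characteristic, and their maps $H_2\to H$ are isomorphisms. Then they are diffeomorphic, compatibly with the orientations and these maps [Kr, Theorems B and D].

**(T2)** The fibre of $\mathcal B(H)\to BSO$ has no homotopy above degree $2$. Hence structures extend over cells of dimension at least $4$.

**(T3)** Suppose $H$ is free. Put
$$P_X(y)=\int_X \exp(y+c/2)\,\hat A(X),\qquad y\in\operatorname{Hom}(H,\mathbb Z).$$
By the index theorem, $P_X$ lies in the group $\mathcal P(H)$ of integer-valued polynomials of degree at most $3$ satisfying $P(-c-y)=-P(y)$.

The homomorphism $\Omega(H)\to\mathcal P(H)$ is injective. Indeed, by surgery every class has a simply connected representative with $H_2\cong H$. The polynomial determines its cubic form and $p_1$. By [Wa, Ju], these and $w_2$ determine the manifold, with its identification $H_2\cong H$, up to summands $S^3\times S^3$.

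Write
$$B(z)=\frac{z^3-z}{6},\qquad s=y(\varepsilon)+1.$$
If $H=\mathbb Z\varepsilon$, a labelled threefold has $P_X=mB(s)+ns$, where $(m,n)=(c_1^3/8,\chi(\mathcal O_X))$. Projective space gives $(8,1)$, and blowing up a point adds $(-1,0)$. Thus $\Omega(\mathbb Z\varepsilon)=\mathbb Z^2$. For general $H$, write $\langle m,n\rangle$ for the image of $(m,n)$ in $\Omega(H)$.

**Lemma 2.1.** *Let $(M,c)$ be as in Theorem A and $H=H_2(M)$. There is a surjection $\Gamma\to H$, with $\Gamma$ free of finite rank, such that $[M]$ lies in the image of $\Omega(\Gamma)$.*

*Proof.* By the Hurewicz theorem and the Whitney trick, generators of $\operatorname{Tors}H_3(M)$ are represented by disjoint embedded $3$-spheres. Their normal bundles are trivial. Let $M^\circ$ be their complement and put $\Gamma=H_2(M^\circ)$.

Since the spheres are torsion classes, $\Gamma\to H$ is onto with free kernel. Hence $\operatorname{Ext}(H,\mathbb Z)\to\operatorname{Ext}(\Gamma,\mathbb Z)$ is onto. It is also zero, because $\operatorname{Ext}(H,\mathbb Z)=\operatorname{Tors}H^3(M)$ is generated by the Poincaré duals of the spheres. So $\Gamma$ is free.

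Surgery on the spheres gives a simply connected manifold with $H_2=\Gamma$. By (T2), it is $\mathcal B(H)$-bordant to $M$. ∎

## 3. Rational curves

Unless qualified, *curve* means a smooth compact rational curve. It has *type* $(a,b)$ if its normal bundle is $\mathcal O(a)\oplus\mathcal O(b)$, and it is *positive* if $a,b\ge1$. A *line* is a curve with a neighbourhood biholomorphic to a neighbourhood of a line in $\mathbb P^3$. Small deformations of lines are lines.

The letter $\Sigma$ always denotes a finite union of curves and points. We use the following standard consequences of deformation theory and Sard's theorem; see [GHS, §2] for the smoothing technique.

**General position.** If $N_C$ is globally generated, a general small deformation of $C$ misses $\Sigma$. If $C$ is positive, small deformations of $C$ pass through every point $p$ near $C$. Their tangent directions at $p$ fill an open set, and a general one meets $\Sigma$ at most in $p$.

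**Smoothing.** Let $D$ be a nodal tree of curves and $C$ a component. Then $N_D|_C$ is obtained from $N_C$ by allowing a simple pole at each node in the direction of the other branch. A section of $N_D$ has such a pole on one branch exactly when it has one on the other. If every $N_D|_C$ is ample, then $D$ deforms to a positive curve through any prescribed smooth point of $D$.

Allowing one pole in a general direction raises the smaller of $a,b$ by one.

Fix a line $K$. A curve $C$ of type $(a,b)$ is *accessible from $K$* if there are lines $L_1,\dots,L_n$, homologous to $K$, such that consecutive members of
$$C,\ L_1,\ \dots,\ L_n,\ K$$
meet. Its *size*, for this chain, is $|a|+|b|+n+1$. An *accessible class* is a sum of classes of accessible curves, with repetitions allowed. Its size is the sum of their sizes.

**Lemma 3.1.** *There is an absolute constant $\kappa$ with the following property. Let $\alpha$ be an accessible class of size $N\geq1$ with $c_1(\alpha)$ even. Let $o\in K$, and let $U$ be an open set meeting $K$. Then some curve through $o$ meets $U$, has class in $\alpha+\mathbb Z[K]$, and has type $(a,a)$ with $1\le a\le\kappa N$.*

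*Proof.* Let $C$ be one of the given curves, of type $(a_1,a_2)$, meeting the next line of its chain at $q$. Attach $|a_1|+|a_2|+2$ general deformations of that line at points of $C$ near $q$. Smooth this tree through $q$. Thus we may assume that all the given curves are positive.

Start from $K$ and work backwards along each chain. Deform each member so that it meets its predecessor in one node and misses $o$ and all other curves already placed. Smooth the resulting tree through $o$. We obtain a positive curve $C'$ meeting $U$. By parity it has type $(d+j,d-j)$ for some $j\ge0$.

Suppose $j>0$. Attach $j$ general deformations of $K$ to $C'$ near $o$, obtaining a tree $D$. The summand $\mathcal O(d+j)\subset N_{C'}$ remains a subbundle of $N_D|_{C'}$, with quotient $\mathcal O(d)$. Let $Z$ consist of $d+1$ smooth points of $D$ on $C'$ and two on each attached line.

On $C'$, a section of $N_D(-Z)$ lies in $\mathcal O(j-1)\subset N_{C'}(-Z)$, so it has no poles. On each attached line it is therefore a section of $\mathcal O(-1)^2$, hence zero. It then vanishes at the $j$ nodes, and so also on $C'$.

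Thus $H^0(N_D(-Z))=0$, while $\chi(N_D(-Z))=0$. By semicontinuity, a smoothing of $D$ through $o$ has type $(a,a)$. Its anticanonical degree is bounded by a constant times $N$, since this holds at every step. ∎

## 4. Gluing

Use coordinates $[z_0:z_1:w_0:w_1]$ on $\mathbb P^3$, and put
$$\rho^2=\frac{|z_1|^2+|w_1|^2}{|z_0|^2+|w_0|^2},\qquad j_t[z_0:z_1:w_0:w_1]=[z_1:tz_0:w_1:tw_0].$$
Then $\rho\circ j_t=|t|/\rho$.

Blow up the lines $\{z=0\}$ and $\{w=0\}$, and divide by the $b$-th roots of unity scaling $z$. This gives
$$Y_b=\mathbb P(\mathcal O(b,0)\oplus\mathcal O(0,b))\longrightarrow\mathbb P^1\times\mathbb P^1,$$
on which $\rho$ and $j_t$ are still defined.

Let $Y$ be $\mathbb P^3$ or $Y_b$, and call $A=\{\rho=0\}$ the *core*. In $\mathbb P^3$ it is a line. In $Y_b$ it is a chain consisting of a fibre and lifts of two rulings, whose classes form a basis of $H_2(Y_b)$.

A *$Y$-tube* in a threefold is an open holomorphic embedding of $\{\rho<1\}\subset Y$. Rescaling $(z_1,w_1)$ shows that every neighbourhood of $A$ contains a tube. Given two disjoint $Y$-tubes and a small $t\ne0$, delete $\{\rho\le|t|\}$ from both and identify the remaining shells by $j_t$. The result is a compact complex manifold.

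**Lemma 4.1.** *Suppose the tubes lie in different simply connected threefolds $X_1,X_2$. The resulting threefold $X$ is simply connected, and*
$$H_2(X)=\operatorname{coker}\big(H_2(Y)\to H_2(X_1)\oplus H_2(X_2)\big),\qquad e(X)=e(X_1)+e(X_2)-e(Y),$$
*where the map is the difference of the two inclusions. For compatible labellings, $[X]=[X_1]+[X_2]-[Y]$.*

*Proof.* Deleting complex curves changes neither $\pi_1$ nor $H_2$, and the shell is diffeomorphic to $Y\setminus\{\rho=0,\infty\}$. Apply van Kampen and Mayer–Vietoris. Cutting along $\rho=|t|^{1/2}$ and exchanging pieces turns $X_1\sqcup X_2$ into $X\sqcup Y$, which gives the last two formulas. ∎

Curves missing the cores survive for small $t$. Chains of lines can also cross the neck. For $aa'\ne0$,
$$L(a,a')=\{z_1=aw_0,\ w_1=a'z_0\}$$
defines a line in $Y$. The two copies of $L(\frac12,\frac12)$, one in each tube, both meet the line $L(\frac12,2t)$ in the shell.

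Any line $K$ equals $L(\frac12,\frac12)$ in some $\mathbb P^3$-tube whose core misses $\Sigma$: take a general line close to $K$ as the core. *Gluing near two lines* will mean using such tubes.

## 5. A handle that kills two homology classes

We use the following theorem of Arnold and Il'yashenko–Pyartli [IP]; see also [GS, Theorem 1.1].

**Linearization theorem.** *Let $E$ be an elliptic curve in a threefold, with normal bundle $N_1\oplus N_2$, where $N_i\in\operatorname{Pic}^0(E)$. Suppose that, for some $C,\tau>0$,*
$$\operatorname{dist}(N_1^m\otimes N_2^n,\mathcal O_E)\ge C(|m|+|n|)^{-\tau}\quad\text{for all }(m,n)\in\mathbb Z^2\setminus0.$$
*Then a neighbourhood of $E$ is biholomorphic to a neighbourhood of the zero section of its normal bundle.*

The condition holds for almost every pair $(N_1,N_2)$. The splitting of the tangent sequence required in [GS] follows from $H^1(N_i^{-1})=0$.

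**Proposition 5.1.** *Let $X$ be a simply connected threefold with lines $L_0,L_1$ and a curve $R$ of type $(1,1)$ meeting both. There is a simply connected threefold $X'$, containing a neighbourhood of any prescribed $\Sigma\subset X$, with*
$$H_2(X')=H_2(X)/\big([L_1]-[L_0],\ [R]-[L_0]\big),\qquad e(X')=e(X)-4.$$
*If $X$ is labelled and the three curves have the same label, then $[X']=[X]-[\mathbb P^3]$, where a line in $\mathbb P^3$ has that label.*

*Proof.* **Step 1: a nodal curve.** Deform the three curves so that they miss $\Sigma$, the lines are disjoint, and $R$ meets $L_i$ in a single node $q_i$. Write $N_R=\mathcal O(1)\otimes\mathbb C^2$. We may assume that the directions $u_0,u_1\in\mathbb C^2$ of the two lines are independent.

Glue thin tubes about $L_0$ and $L_1$ to each other, obtaining $X_t$. As in Lemma 4.1,
$$\pi_1(X_t)=\mathbb Z,\qquad H_2(X_t)=H_2(X)/([L_1]-[L_0]),\qquad e(X_t)=e(X)-4.$$

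Blow up $L_0$ and $L_1$, with exceptional quadrics $Q_0,Q_1$. Identify the quadrics by exchanging their rulings. The two tubes become disc bundles in mutually dual line bundles, and $j_t$ becomes the equation $uv=t$ in the fibre coordinates. Thus $X_t$ is a smoothing of the normal crossing space $X_0$ obtained by identifying $Q_0$ with $Q_1$.

Choose the tubes so that the two points $\tilde R\cap Q_i$ of the strict transform $\tilde R$ are identified. Then $\tilde R$ becomes a nodal curve $E_0\subset X_0$ of arithmetic genus one. In suitable coordinates $(u,v,y_1,y_2)$ on the total space near the node, $E_0$ is given by $uv=y_1=y_2=0$. So it is a local complete intersection in $X_0$.

**Step 2: its normal bundle.** The bundle $N_{\tilde R}$ consists of the sections of $N_R$ whose value at $q_i$ lies in $\mathbb Cu_i$. It is trivial, with basis
$$\sigma_0=m_1u_0,\qquad \sigma_1=m_0u_1,$$
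where $m_i$ is a linear form vanishing at $q_i$.

At $Q_0$, the fibre of $Q_0\to L_0$ has direction $\sigma_1$, and the other ruling has direction $\sigma_0-k_0\sigma_1$ for some $k_0$. At $Q_1$, the corresponding directions are $\sigma_0$ and $\sigma_1-k_1\sigma_0$. Hence $N_{E_0}$ is obtained by gluing the two fibres by
$$\sigma_0-k_0\sigma_1\mapsto\alpha\sigma_0,\qquad \sigma_1\mapsto\beta(\sigma_1-k_1\sigma_0).$$
By changing one tube with projective transformations, we can vary $(\alpha,\beta)\in(\mathbb C^*)^2$ freely.

This matrix has trace $\alpha+(1-k_0k_1)\beta$ and determinant $\alpha\beta$. These two functions have generically nonzero Jacobian. So near a general $(\alpha,\beta)$, the eigenvalues $\mu_1,\mu_2$ are distinct, differ from $1$, and are local coordinates. Then $N_{E_0}$ is a sum of two distinct nontrivial line bundles of degree zero, and
$$H^0(N_{E_0})=H^1(N_{E_0})=0.$$

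**Step 3: a linearizable elliptic curve.** It follows that $E_0$ deforms uniquely with $(\alpha,\beta,t)$. Near the node the deformed curve is a graph over $\{uv=t\}$. So the family of curves is pulled back from the Tate family $\mathbb C^*/q^{\mathbb Z}$, with $q=t\cdot(\text{unit})$.

The splitting of the normal bundle persists, because $\operatorname{Hom}$ and $\operatorname{Ext}^1$ between its two summands vanish. The summands have constant multipliers depending holomorphically on the parameters and extending $\mu_1,\mu_2$. Thus $(\mu_1,\mu_2,q)$ are local coordinates on the parameter space.

Fix a small $q\neq0$ and choose $\mu_1,\mu_2$ to satisfy the linearization theorem. We obtain an elliptic curve $E\subset X_t$, missing $\Sigma$, with a linear neighbourhood.

The curve $E$ crosses the middle of the neck in one circle. Hence a primitive loop $\gamma$ on $E$ generates $\pi_1(X_t)$. Moreover,
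$$[E]=[R]-[L_0].$$
To see this, attach both discarded tubular neighbourhoods to $X_t$ along the middle of the neck. This does not change $H_2$. Cutting $E$ there and adding two fibre discs gives the class of $R$. The two discs together form a line in the copy of $\mathbb P^3$ made from the two neighbourhoods.

**Step 4: surgery on $E$.** Present $E$ as $\mathbb C^*/p^{\mathbb Z}$, with $|p|>1$, so that the unit circle represents $\gamma$. Its normal bundle is the quotient of $\mathbb C^*\times\mathbb C^2$ by
$$g(\zeta,\xi_1,\xi_2)=(p\zeta,a_1\xi_1,a_2\xi_2).$$
Multiplying the $\xi_i$ by powers of $\zeta$, we arrange that $0<|a_i|<1$. The quotient of $\mathbb C\times(\mathbb C^2\setminus0)$ by $g$ is then a line bundle over the Hopf surface $V=\{\zeta=0\}$.

The real flow $g^\theta$ defines a circle action on both quotients. For small $\delta$, let $\nu$ and $\nu'$ be the unions of the orbits through
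$$\{|\zeta|=\delta,\ |\xi|\le1\}\qquad\text{and}\qquad\{|\zeta|\le\delta,\ |\xi|=1\}.$$
These are compact neighbourhoods of $E$ and $V$, and $\nu\setminus E=\nu'\setminus V$ holomorphically. Replacing $\nu$ by $\nu'$ therefore gives a threefold $X'$.

Smoothly, we have replaced $S^1\times S^1\times D^4$ by $S^1\times D^2\times S^3$, with $\gamma$ bounding the disc. So $\pi_1(X')=1$. In the Mayer–Vietoris sequence, $H_2(\nu')=0$ and
$$H_1(\partial\nu)\to H_1(X_t\setminus E)\oplus H_1(\nu')$$
is an isomorphism. Thus $H_2(X')=H_2(X_t)/[E]$. Also $e(X')=e(X_t)$.

**Step 5: the bordism class.** The labelling descends to $X'$. By (T2), the structure on $X'\setminus\nu'$ extends over $\nu$. Then $[X_t]-[X']$ is represented by $\nu\cup-\nu'=S^1\times S^5$. This bounds $S^1\times D^6$ as a $\mathcal B(H)$-manifold, again by (T2).

Cut $X_t$ along the neck and extend its structure over the neighbourhoods of $L_0,L_1$. This recovers $X$ with its labelling. The two neighbourhoods together form $\mathbb P^3$, so $[X]-[X_t]=[\mathbb P^3]$. ∎

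From now on, all operations are performed away from the finitely many curves and chains that are still needed. Those curves therefore keep their neighbourhoods and remain accessible.

## 6. Imposing arbitrary relations

Blowing up any point of the diagonal in $(\mathbb P^1)^3$ turns the diagonal into a line. Indeed, take the point $(\infty,\infty,\infty)$. Near the strict transform, the inclusion $\mathbb C^3\subset\mathbb P^3$ extends to an open embedding. The same holds for every curve of tridegree $(1,1,1)$, since these are all equivalent under automorphisms.

A *register* in a threefold $X$ consists of:

- a curve $\Delta$ with a neighbourhood biholomorphic to one of this diagonal;
- a line $K$ meeting $\Delta$ in two distinct points $o,o'$.

Put $\varepsilon_X=[\Delta]-[K]$. Choose a neighbourhood $U$ of $o'$, not containing $o$, such that each $p\in U$ lies on a small deformation of $\Delta$ through $o$.

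**Proposition 6.1.** *Let $X$ be a simply connected labelled threefold with a register, where $K$ and $\Delta$ have labels $2\varepsilon$ and $3\varepsilon$. Let $C_1,\dots,C_r$, with $r\ge0$, be curves through $o$ meeting $U$. Suppose $C_i$ has type $(a_i,a_i)$ with $a_i\ge1$, and label $(a_i+1)\varepsilon$. For each integer $h\ge\sum a_i$, there is a simply connected labelled threefold $X'$ with*
$$H_2(X')=H_2(X)\big/\big([C_i]-[K]-(a_i-1)\varepsilon_X\big)_{i=1}^r,$$
$$e(X')=e(X)-2r,\qquad [X']=[X]+\langle r,0\rangle-h\langle10,1\rangle.\tag{1}$$
*It contains a neighbourhood of the register and of any prescribed $\Sigma$.*

*Proof.* Deform the $C_i$ through $o$ into general position. Blow up $a_i-1$ points of each $C_i\cap U$, and further general points of $U$, making $2h-r$ points in all. Give the class $\ell_p$ of a line in each exceptional plane the label $\varepsilon$.

Each $C_i$ becomes a curve of type $(1,1)$ through $o$. For each blown-up point $p$, a general deformation of $\Delta$ through $o$ and $p$ becomes a line $\Delta_p$ of class $[\Delta]-\ell_p$. This gives $2h$ curves through $o$, at least half of which are lines.

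Arrange them in $h$ pairs, each containing a line. Apply Proposition 5.1 to each pair together with $K$. The relations are $\ell_p=\varepsilon_X$ and those stated. The Euler characteristic changes by $2(2h-r)-4h$, and the class by $-(2h-r)\langle1,0\rangle-h\langle8,1\rangle$. ∎

Call a simply connected labelled threefold *marked* if it has a register with $[K]=2\varepsilon_X$, where $\varepsilon_X$ has label $\varepsilon$. Accessibility in a marked threefold refers to $K$.

**Lemma 6.2.** *There is a marked threefold with $H_2=\mathbb Z\varepsilon_X$ and $e=4$.*

*Proof.* Blow up a general point of $(\mathbb P^1)^3$. Let $\Delta$ be the diagonal. Let $K$ be the strict transform of a curve of tridegree $(1,1,1)$ through that point and two points $o,o'\in\Delta$. Then $H_2$ has basis $f_1,f_2,f_3,\varepsilon_X$, where the $f_i$ are the three rulings. Label all four classes $\varepsilon$.

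Take general curves through $o,o'$ of tridegrees $(2,2,1)$, $(1,2,2)$ and $(2,2,2)$. The first two are graphs, of type $(4,4)$. The normal bundle of the third is the cokernel of a map $\mathcal O(2)\to\mathcal O(4)^3$ given by three independent quadrics, so its type is $(5,5)$.

Proposition 6.1 imposes
$$f_1+f_2=f_2+f_3=2\varepsilon_X,\qquad f_1+f_2+f_3=3\varepsilon_X.$$
Equivalently, every $f_i=\varepsilon_X$. The Euler characteristic becomes $10-6=4$. ∎

Lemma 3.1 and Proposition 6.1 give the following.

**Corollary 6.3.** *Let $X$ be marked, and let $\alpha_1,\dots,\alpha_r$ be accessible classes with labels in $\mathbb Z\varepsilon$ and total size $N$. For every $h\ge\kappa N$, there is a marked $X'$ satisfying (1), with*
$$H_2(X')=H_2(X)\big/\big(\alpha_i-\tfrac12c_1(\alpha_i)\varepsilon_X\big)_{i=1}^r.$$

A *block* is a simply connected threefold $Z$ with $b_3=0$, together with a line $L$ and a basis $[L],\alpha_1,\dots,\alpha_r$ of $H_2(Z)$ in which every $\alpha_i$ is accessible from $L$. Its *size* is the total size of the $\alpha_i$. Labellings of blocks always send $[L]$ to $2\varepsilon$.

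**Proposition 6.4.** *Let $X$ be marked and $Z$ a labelled block. Suppose that for each $i$ there is a class $\beta_i\in H_2(X)$, accessible or zero, such that the labels of $\alpha_i$ and $\beta_i$ sum to an element of $\mathbb Z\varepsilon$. Then for all large $h$ there is a marked $X'$ with*
$$H_2(X')=H_2(X),\qquad e(X')=e(X),$$
$$[X']=[X]+[Z]+\langle r-8,-1\rangle-h\langle10,1\rangle.$$
*If all $\beta_i=0$, every $h\ge3\kappa\operatorname{size}(Z)$ is allowed.*

*Proof.* Glue $X$ and $Z$ near $K$ and $L$. This adds free generators $\alpha_1,\dots,\alpha_r$ to $H_2$, adds $2r$ to $e$, and adds $[Z]-\langle8,1\rangle$ to the class. Each chain ending at $L$ extends to $K$ by adding two lines.

Apply Corollary 6.3 to the classes $\alpha_i+\beta_i$. The $i$-th relation expresses $\alpha_i$ as an element of $H_2(X)$. ∎

## 7. The blocks

Accessibility will follow from one observation. Suppose a holomorphic map from an open subset of $\mathbb P^3$ to $Z$ embeds a neighbourhood of almost every line, and that the resulting lines in $Z$ are homologous. Call them *developed lines*.

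Any two developed lines are joined by a chain of three others. Indeed, the small deformations meeting each of them sweep out an open set, and almost every pair of points of $\mathbb P^3$ spans a line that is embedded. The chain can avoid any $\Sigma$ that the two lines avoid.

So every curve meeting a developed line is accessible through at most four lines. In particular, this holds for a suitable general member of any family of curves covering a dense subset of $Z$.

In this section, labels lie in a free group $\Gamma$ with homomorphism $c$ and element $\varepsilon$. Put $\Gamma_0=\ker c$. For $\gamma,\gamma'\in\Gamma_0$, write $u=y(\gamma)$ and $v=y(\gamma')$. If $c$ is onto, we take $\varepsilon=2\eta$ with $c(\eta)=1$. Put $T(z)=z(z+1)/2$.

### 7.1. Modifications of projective space

**(a)** Blow up a point of $\mathbb P^3$, and label the exceptional line class $\varepsilon+\gamma$. By Riemann–Roch,
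$$P=B(2s)-B(s+u).$$

**(b)** Blow up two points, with labels $\varepsilon-\gamma$ and $\varepsilon$, and flop the line joining them. That line has label $\gamma$, so
$$P=B(2s)-B(s)-B(s-u)-B(u).$$

**(c)** Suppose $c$ is onto. Blow up a point, with label $\varepsilon-\gamma$, and then the strict transform of a line through it. That curve has type $(0,0)$ and label $\varepsilon+\gamma$. Label the new exceptional fibre $\eta+\gamma'$. Then
$$P=B(2s)-B(s-u)-(s+u)\,T(y(\eta)+v).$$

These are blocks. A basis is given by a general line and the strict transforms of general lines meeting each blow-up centre.

### 7.2. The flag block

Let $\mathrm{Fl}=\{x\cdot x'=0\}\subset\mathbb P^2\times\mathbb P^2$. Consider the birational map $\mathbb P^3\dashrightarrow\mathrm{Fl}$ given by
$$[a:b:d:w]\longmapsto\big([ab:bd:ad],\ [abd:adw:-b(ab+dw)]\big).$$
It contracts the planes $a=0$, $b=0$ and $d=0$ to three distinct points. Let $Z_{\mathrm{fl}}$ be the blow-up of those points.

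The image of a general line has bidegree $(2,3)$ and passes through all three points. Its anticanonical degree in $Z_{\mathrm{fl}}$ is therefore at most $10-6=4$. The Jacobian along the line is thus a nonzero section of a line bundle of degree at most zero, so it vanishes nowhere. Being birational, the map is an open embedding near the line.

A basis of $H_2$ is given by this line, general fibres of the two projections, and general curves of bidegree $(1,1)$ through the first point and through the second. These all move in covering families. Thus $Z_{\mathrm{fl}}$ is a block with $r=4$. Labelled by $\frac12c_1\cdot\varepsilon$, it has class
$$[Z_{\mathrm{fl}}]=\langle3,1\rangle.$$

### 7.3. Blocks with large $c_1^3$

**Lemma 7.1.** *For each odd $n>0$, there is a block $Z_n$ with $r=14$ and size $O(n)$. For every $\gamma\in\Gamma_0$, it has a labelling with*
$$P_{Z_n}=n^2B(s+2u)+(\text{a polynomial independent of }n).$$
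*For $\gamma=0$, the labelling is $\frac12c_1\cdot\varepsilon$.*

*Proof.* Let $S$ be the minimal resolution of the quotient of $\mathbb P^1\times\mathbb P^1$ by $(x_1,x_2)\mapsto(-x_1,-x_2)$. In the coordinates $x_1x_2$ and $x_1/x_2$, it is $\mathbb P^1\times\mathbb P^1$ blown up at its four torus-fixed points. The fibrations $x_1^2$ and $x_2^2$ have fibre classes
$$F_1=h_1+h_2-E_1-E_3,\qquad F_2=h_1+h_2-E_2-E_4,$$
where the $h_i$ are the rulings and the $E_i$ the exceptional curves. Thus $F_1+F_2=-K_S$ and $F_1F_2=2$. Together with $F_1,F_2$, the classes
$$h_1,\qquad h_2,\qquad h_1+h_2-E_1,\qquad h_1+h_2-E_2\tag{2}$$
form a basis of $H_2(S)$. All six are represented by covering families of curves.

Let $W=\mathbb P(\mathcal O(nF_1)\oplus\mathcal O(nF_2))\to S$. Since $n$ is odd, $c_1(W)$ is even. Away from the fibres over the four fixed points, $Y=Y_{2n}$ is an étale double cover of an open subset of $W$.

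Translate the core of $Y$ so that its fibre lies over a general point $(x_1,x_2)$. It misses those four fibres and is disjoint from its image under the covering involution. We therefore get $Y$-tubes in $W$, and two general choices give disjoint tubes. Glue three copies of $W$ in a chain along such tubes, and call the result $Z_n$.

The image of $H_2(Y)$ in $H_2(W)$ is the rank-three summand spanned by the fibre class $f$ and lifts of $F_1,F_2$. By Lemma 4.1, $Z_n$ is simply connected and $H_2(Z_n)$ is free of rank $21-6=15$. Also $e(Z_n)=48-16=32$, so $b_3=0$.

A line $L$ in a tube projects to the class $F_1+F_2$. Hence a basis of $H_2(Z_n)$ consists of $L$, $f$, any lift of $F_1$, and any lifts of the classes (2) in each copy of $W$.

Over a general curve in one of these classes on $S$, the threefold $W$ is a Hirzebruch surface $\mathbb F_m$ with $m\le2n$. Choose as lifts its general sections of self-intersection $m$. They move in covering families, miss the cores, and have globally generated normal bundles of degree $O(n)$.

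The rational map $\mathbb P^3\dashrightarrow Y\dashrightarrow W$ embeds a neighbourhood of a general line, because it does so for general lines in a tube. The resulting developed lines, together with the chains across necks from §4, give chains of bounded length. So the size is $O(n)$.

Let $\omega$ be the first Chern class of the relative tangent bundle of $W$ or $Y$. Then $\omega(L)=0$, and
$$\alpha\longmapsto\tfrac12c_1(\alpha)\varepsilon+\omega(\alpha)\gamma$$
defines compatible labellings.

On any bundle $\mathbb P(\mathcal O(D_1)\oplus\mathcal O(D_2))$ over a surface $S'$, this labelling gives
$$y+\tfrac c2=\tfrac{s+2u}{2}\,\omega-\tfrac s2K_{S'},\qquad \omega^2=(D_1-D_2)^2,\qquad p_1=\omega^2+p_1(S').$$
Hence $P$ is $\frac14(D_1-D_2)^2B(s+2u)$ plus terms independent of $D_1,D_2$. The number $(D_1-D_2)^2$ is $-4n^2$ for $W$ and $-8n^2$ for $Y$. The formula follows from $[Z_n]=3[W]-2[Y]$. ∎

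### 7.4. Blocks with large $\chi(\mathcal O)$

**Lemma 7.2.** *For each odd $k\ge3$, there is a block $Z'_k$ with $r=23$, even $c_1$, and size bounded independently of $k$. Labelled by $\frac12c_1\cdot\varepsilon$, it has class*
$$[Z'_k]=\big\langle 4-5k,\ \tfrac{3k+5}{2}\big\rangle.$$

*Proof.* **Construction.** The sections
$$(a\zeta_0+\bar b\zeta_1,\ b\zeta_0-\bar a\zeta_1),\qquad a,b\in\mathbb Z[i],$$
form a lattice in every fibre of $\mathcal O(1)^2\to\mathbb P^1$. Divide by this lattice, blow up the sixteen half-period sections, and divide by $\pm1$. This gives a smooth family $\mathcal K_1\to\mathbb P^1$ of Kummer K3 surfaces.

Let $\mathcal K_k$ be its pullback by a general map of degree $k$. It arises in the same way from $\mathcal O(k)^2$. It is simply connected, with $e=48$ and
$$H_2(\mathcal K_k)=H_2(\mathrm{K3})\oplus\mathbb Z[\sigma],$$
where $\sigma$ comes from a general section of $\mathcal O(k)^2$. Its first Chern class is $2k+2$ times the fibre class. So $c_1^3=0$ and $\chi(\mathcal O)=c_1c_2/24=2k+2$.

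Blow up $k$ general points $p_1,\dots,p_k$ of $\sigma$, with exceptional line classes $\ell_j$. Let $m_j$ be a linear form on the base vanishing under $p_j$. For each $i$, the map
$$\mathcal O(1)^2\to\mathcal O(k)^2,\qquad \xi\mapsto\sigma+\xi\prod_{j\ne i}m_j,$$
lifts to an open embedding into the blow-up at the points $p_j$ with $j\ne i$.

The total space of $\mathcal O(1)^2$ is $\mathbb P^3$ minus a line. Almost every section gives a section missing $p_i$ and all half-periods. We thus obtain developed lines of class
$$[L_i]=[\sigma]-\sum_{j\ne i}\ell_j.$$
Choose $L_1,\dots,L_k$ through a common general point. Apply Proposition 5.1 to $(L_1,L_{2j},L_{2j+1})$ for $1\le j\le(k-1)/2$, and call the result $Z'_k$.

These handles identify all the $\ell_j$. Thus $H_2(Z'_k)$ is free of rank $24$ and $e=50$, so $b_3=0$. The class is
$$\langle0,2k+2\rangle-k\langle1,0\rangle-\tfrac{k-1}2\langle8,1\rangle,$$
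as claimed.

**An accessible basis.** We choose the following curves and chains before attaching the handles. The line $L_1$ and the strict transform of $\sigma$, which has type $(0,0)$, form a basis modulo $H_2(\mathrm{K3})$.

The K3 lattice is generated by classes of square $-2$. The period of any such class along $\mathcal K_1$ is a section of $\mathcal O(2)$, so the class has type $(1,1)$ on some fibre. On a K3 surface, every $(1,1)$-class of square $-2$ is an integral combination of $(-2)$-curves. Hence finitely many curves in fibres of $\mathcal K_1$ generate $H_2(\mathrm{K3})$.

Lift them to unramified fibres of $\mathcal K_k$, where their types are unchanged. Those that are not exceptional curves of the Kummer construction meet developed lines in the family of $L_1$.

Replace an exceptional curve $C$ by a section through $p_2,\dots,p_k$ that crosses the corresponding half-period transversally once and is otherwise general. Its class is $[L_1]-[C]$. Its normal bundle has degree $2$ and contains $\mathcal O(1)\oplus\mathcal O$, so its type is $(1,1)$ or $(2,0)$. It too meets developed lines.

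Modulo $[L_1]$, we now have a generating set of $H_2(\mathrm{K3})$ that is independent of $k$ and is represented by accessible curves of bounded size.

The monoid spanned by a finite generating set of a lattice of rank at least two contains a basis. Indeed, it contains all lattice points in some translate of its cone. Choose a primitive interior vector there, extend it to a basis, and add large multiples of it to the other basis vectors. Fixing such a basis once proves the uniform bound. ∎

## 8. Proof of Theorem A

We use an elementary fact: *a submonoid of a lattice is a subgroup if no nonzero real linear functional is nonnegative on it.* Indeed, its convex cone is the whole space. So for each element $x$, some $-Nx$ with $N\ge1$ belongs to the monoid, and hence so does $-x$.

**Proposition 8.1.** *For every marked $X$ and every $(m,n)\in\mathbb Z^2$, there is a marked $X'$ with the same labelled $H_2$, the same Euler characteristic, and $[X']=[X]+\langle m,n\rangle$.*

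*Proof.* The pairs for which this holds for every marked $X$ form a monoid. It contains $-(10,1)$, by Proposition 6.1 with $r=0$.

Apply Proposition 6.4 with all $\beta_i=0$ to $Z_{\mathrm{fl}}$, $Z_n$ and $Z'_k$. By the size bounds, the monoid contains vectors
$$(-1,0)-h(10,1),\qquad n^2(1,0)+O(n),\qquad k(-5,\tfrac32)+O(1),$$
for some $h$ and all large odd $n,k$.

A functional $(a,b)$ that is nonnegative on the monoid therefore satisfies
$$a\ge0,\qquad b\le-10a,\qquad b\ge\tfrac{10}3a.$$
So it is zero, and the monoid is a group. This group contains $(10,1)$ and $(1,0)$, hence equals $\mathbb Z^2$. ∎

**Proposition 8.2.** *Let $\Gamma$ be free, as in §7. Then $\mathcal P(\Gamma)$ is generated as a monoid by $\pm s$, $\pm B(s)$, and the polynomials of labelled blocks.*

*Proof.* **Generation as a group.** The group $G$ generated by these polynomials contains every $B(s+u)$ and $B(u)$, by blocks (a) and (b).

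Put $z=s$ if $c(\Gamma)=2\mathbb Z$, and $z=y(\eta)$ if $c$ is onto. With $y_0=y|_{\Gamma_0}$, the pair $(z,y_0)$ gives integral coordinates. The involution $y\mapsto-c-y$ sends it to $(-z,-y_0)$ in the first case and to $(-1-z,-y_0)$ in the second. We claim that $G$ contains:

1. every element of $\mathcal P(\Gamma)$ depending only on $z$;
2. for each $u$, an element vanishing at $y_0=0$ and equal to $uT(z)$ plus terms of degree at most one in $z$;
3. for each $u,v$, an element equal to $uvz$ plus a function of $y_0$.

If $z=s$, the first group has basis $s,B(s)$. For the other two items, use
$$B(s+u)-B(s)\quad\text{and}\quad B(s+u+v)-B(s+u)-B(s+v)+B(s).$$

If $c$ is onto, then $s=2z+1$. The first group has basis $s$ and
$$\frac{z(z+1)(2z+1)}6=B(s)-sT(z),$$
as one checks by evaluating at $z=0,1$. Blocks (c) put $sT(z)$ and every $uT(z+v)$ in $G$. For the other two items, use $uT(z)$ and $uT(z+v)-uT(z)$. This proves the claim.

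Now let $P\in\mathcal P(\Gamma)$. Using item 1, arrange that $P(z,0)=0$. Then
$$P=P_0(y_0)+zP_1(y_0)+T(z)P_2(y_0),$$
with integer-valued coefficients vanishing at zero and $P_2$ linear. Remove $P_2$ using item 2. The symmetry now makes $P_1$ even. So $P_1$ is an integer-valued quadratic form, and hence an integral combination of products $uv$. Remove it using item 3.

What remains is an odd integer-valued polynomial of degree at most three in $y_0$. Every such polynomial is an integral combination of the $B(u)$. This follows by induction on the rank: repeat the argument for $z=s$ with one coordinate $u_1$ in place of $s$, using $u_1=B(2u_1)-8B(u_1)$. Thus $G=\mathcal P(\Gamma)$.

The same argument shows that, in both cases, $s$, the $B(s+u)$ and the $B(u)$ span $\mathcal P(\Gamma)\otimes\mathbb R$.

**Generation as a monoid.** Let $\theta$ be a linear functional that is nonnegative on the monoid. It vanishes on $s$ and $B(s)$.

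Blocks (a) give $\theta(B(s+u))\le0$. Lemma 7.1, with $n\to\infty$, gives $\theta(B(s+2u))\ge0$. So the polynomial function $\gamma\mapsto\theta(B(s+u))$ vanishes on $2\Gamma_0$, and hence identically.

Blocks (b) now give $\theta(B(u))\le0$. Replacing $u$ by $-u$ gives equality. Therefore $\theta=0$, and the monoid equals $G$. ∎

**Proof of Theorem A.** Let $H=H_2(M)$. By Lemma 2.1, choose a surjection $\Gamma\to H$ from a free group and a class $\mathfrak m\in\Omega(\Gamma)$ mapping to $[M]$. By hypothesis, $c(\Gamma)$ is $\mathbb Z$ or $2\mathbb Z$. Choose $\varepsilon\in\Gamma$ as in §7, and use its image in $H$.

*Step 1: realize $\Gamma$.* Choose a basis $\gamma_1,\dots,\gamma_d$ of $\Gamma_0$, and put $\gamma_0=-\sum_{i\geq1}\gamma_i$. Start with the marked threefold of Lemma 6.2.

For $0\le i\le d$, glue on, near $K$, a one-point blow-up of $\mathbb P^3$ whose exceptional line class $\ell_i$ has label $\varepsilon-\gamma_i$. If $c$ is onto, also glue on the blow-up of $\mathbb P^3$ along a line, with exceptional fibre $f$ labelled $\eta$.

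The classes $[K]-\ell_i$ and, when present, $[K]-f$ are accessible. Their labels generate $\Gamma/\mathbb Z\varepsilon$ as a monoid. Apply Corollary 6.3 to $\sum_i([K]-\ell_i)$ and, when present, $2([K]-f)$. This imposes
$$\sum_i\ell_i=(d+1)\varepsilon_X,\qquad 2f=\varepsilon_X.$$
We obtain a marked threefold $X$ with $H_2(X)\cong\Gamma$ and $e(X)=2+2\operatorname{rank}\Gamma$. Every element of $\Gamma/\mathbb Z\varepsilon$ is represented by an accessible class.

*Step 2: adjust the bordism class.* The last property allows us to apply Proposition 6.4 to any labelled block, and it persists afterwards. By Proposition 8.2 and (T3), finitely many applications give
$$[X]=\mathfrak m+\langle m,n\rangle$$
for some $m,n$, with $H_2(X)$ and $e(X)$ unchanged.

*Step 3: realize $H$ and $b_3$.* Compose the labelling with $\Gamma\to H$. Let $\delta_1,\dots,\delta_r$ be a basis of the kernel, followed by $b_3(M)/2$ zeros. Choose accessible classes congruent to the $\delta_i$ modulo $\mathbb Z\varepsilon_X$.

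Since $c(\delta_i)=0$, Corollary 6.3 kills exactly the $\delta_i$. The resulting marked threefold has $H_2\cong H$ and
$$e=2+2\operatorname{rank}\Gamma-2r=2+2b_2(M)-b_3(M)=e(M).$$
Its class differs from $[M]$ by some $\langle m',n'\rangle$.

*Step 4: conclude.* Remove this difference using Proposition 8.1. By (T1), the resulting threefold is diffeomorphic to $M$, compatibly with the orientations and labellings. Its first Chern class therefore corresponds to $c$. ∎
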